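\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fS}{\mathfrak S}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title[The hyperbolic prime number theorem in higher rank]{The hyperbolic prime number theorem for $SL(n,\Z)$, $n\ge4$, and prime values on units of division algebras}
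\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hyperbolic prime number theorem, affine sieve, circle method, bilinear forms, division algebras}

\begin{abstract}
For every $n\ge4$ we prove an asymptotic formula for the number of matrices in $SL(n,\Z)$, in a large ball, for which the sum of the squares of the entries is prime. We also prove the corresponding formula, and hence the conjecture of Bourgain, Gamburd and Sarnak, for systems of polynomials of large rank on the norm one units of a division algebra.
\end{abstract}

\maketitle

\section{Introduction}

The Bateman--Horn conjecture predicts how often a polynomial is prime at integer points. It is natural to ask the same question when the point runs over an arithmetic group. The basic example is $\|\gamma\|^2=\sum_{i,j}\gamma_{ij}^2$ on $SL(n,\Z)$. In $2009$, Friedlander \& Iwaniec \cite{FI} studied the case $n=2$ under the name of the hyperbolic prime number theorem. They found the order of magnitude of the number of prime values, assuming a hypothesis of Elliott--Halberstam type. Unconditional results for $n=2$ concern almost prime and square-free values (see \cite{Se}, \cite{SX} for recent work). The analogous existence question for $SL(2,\Z[i])$ was settled by Bourgain \& Kontorovich \cite{BK1}.

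Bourgain, Gamburd \& Sarnak \cite[Conjecture 1.4]{BGS} conjectured, for general groups and polynomials, that the points with prime values are Zariski dense when there is no local obstruction. In $2010$, Nevo \& Sarnak \cite[(1.4)]{NS} conjectured an asymptotic formula for the number of such points in norm balls of $SL(n,\Z)$. They proved upper bounds of the expected order for primes, and lower bounds of that order for almost primes. Zariski density is known in special cases, for instance for the entries of a matrix of fixed determinant (\cite{NS}; see also \cite{HN}). Unit groups of division algebras contain no unipotent elements, so one cannot look for primes along affine lines in them. For these groups, in prime degree, Nevo \& Sarnak obtained values of $f$ with at most $6\deg f+t\log t$ prime factors, where $t$ is the number of irreducible factors of $f$. For prime number theorems on affine space in many variables, see \cite{DS} and \cite{KW}.

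In this paper we prove the hyperbolic prime number theorem for all $n\ge4$, and we treat polynomials of any degree on division algebras of large degree. Let $\mathbb D$ be a central simple algebra of degree $n$ over $\Q$, with a fixed identification $\mathbb D\otimes\R=M_n(\R)$. Let $\cO$ be an order in $\mathbb D$ and put
\[
\Gamma=\cO\cap SL(n,\R),\qquad \Gamma_T=\{\gamma\in\Gamma:\|\gamma\|\le T\},\qquad \nu=n^2-n .
\]
Then $|\Gamma_T|\sim cT^\nu$ with $c>0$. Let $f=(f_1,\dots,f_R)$ be polynomials on $\cO$ of degree $d\ge2$, with integer coefficients in a $\Z$-basis of $\cO$. Let $\rho(k)$ be the proportion of the image of $\Gamma$ in $\cO/k\cO$ on which $f_1\cdots f_R\equiv0\pmod k$, and define
\[
\fS(f)=\prod_p\big(1-\rho(p)\big)\Big(1-\frac1p\Big)^{-R}.
\]
We extend the von Mangoldt function $\Lambda$ and the M\"obius function $\mu$ to even functions on $\Z$ vanishing at $0$. Our main result is the following.

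\begin{theorem}\label{T1}
Let $n\ge4$, $\cO=M_n(\Z)$, $h\in\Z$ and $f(\gamma)=\|\gamma\|^2+h$. Then for every $A>0$ we have
\[
\sum_{\substack{\gamma\in SL(n,\Z)\\ \|\gamma\|\le T}}\Lambda\big(\|\gamma\|^2+h\big)=\fS(f)\,|\Gamma_T|+O\Big(\frac{T^{n^2-n}}{(\log T)^{A}}\Big).
\]
The same sum with $\mu$ in place of $\Lambda$ is $O(T^{n^2-n}(\log T)^{-A})$.
\end{theorem}

\noindent
Here $\fS(f)>0$ for every $h$, because $f$ takes the consecutive values $n+h$ and $n+h+1$.

For a system $F=(F_1,\dots,F_R)$ of forms of the same degree at least $2$ in $m$ variables, define its rank by
\[
\cB(F)=\min_{c\in\C^R\setminus\{0\}}\codim\{z\in\C^m:\nabla(c\cdot F)(z)=0\}.
\]

\begin{theorem}\label{T2}
Let $\mathbb D$ be a division algebra, and let $F_i$ be the part of $f_i$ of degree $d$. Suppose that
\[
\cB(F)\ge 2^{d+4}d^{1/2}R\,n^{3/2}.
\]
Then for every $A>0$ we have
\[
\sum_{\gamma\in\Gamma_T}\Lambda(f_1(\gamma))\cdots\Lambda(f_R(\gamma))=\fS(f)\,|\Gamma_T|+O\Big(\frac{T^{n^2-n}}{(\log T)^{A}}\Big).
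\]
The same sum with $\mu$ in place of $\Lambda$ is $O(T^{n^2-n}(\log T)^{-A})$.
\end{theorem}

\noindent
There are $n^2$ variables. Hence the hypothesis holds for every single polynomial with nonsingular leading form as soon as $n\ge4^{d+4}d$.

\begin{remark}
The implied constants depend on $\Gamma$, $f$ and $A$. They are ineffective, since we use the Siegel--Walfisz theorem. No unproved hypothesis is needed.
\end{remark}

\noindent
Removing the weights gives the asymptotic formula and the density statement of the two conjectures above.

\begin{corollary}\label{C1}
Let $\Gamma$ and $f$ be as in Theorem \ref{T1} or Theorem \ref{T2}, and suppose that no prime divides $f_1\cdots f_R(\gamma)$ for all $\gamma\in\Gamma$. Then $\fS(f)>0$ and
\[
\#\{\gamma\in\Gamma_T:\ |f_1(\gamma)|,\dots,|f_R(\gamma)|\text{ are prime}\}\sim\fS(f)\frac{|\Gamma_T|}{(d\log T)^R}.
\]
The elements of $\Gamma$ at which all the $|f_i|$ are prime are Zariski dense in $SL(n)$.
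\end{corollary}

\begin{remark}
We do not settle the cases $n=2$ and $n=3$ of Theorem \ref{T1}. The exponent $n(n-3)/2$ in our key estimate \eqref{key} is positive only for $n\ge4$.
\end{remark}

We average over $\Gamma_T$ with the help of additive characters. The sums that arise are made bilinear by writing $\gamma=xy$ with $x,y\in\Gamma$ of norm about $T^{1/2}$. This use of the group law is due to Bourgain \& Kontorovich \cite{BK2}, who worked in $SL(2,\Z)$ and applied it to the polynomial $\|\gamma\|^2$ in \cite{BK3}. We need two further ingredients. The first is a factorisation of almost all of the ball, which makes an asymptotic formula possible. The second is a bound, valid at every scale, for the number of factors in a short progression.

\section{Preliminaries}

This section collects the counting results and the exponential sum estimates that we need. We call the setting of Theorem \ref{T1} \emph{case I} (so that $R=1$, $d=2$) and that of Theorem \ref{T2} \emph{case II}. We write $G=SL(n,\R)$, $e(t)=e^{2\pi it}$ and $\cL=\log T$, with $T$ large. Implied constants, including exponents written $O(1)$, may depend on $\Gamma$, $f$ and $A$.

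\subsection{Lattice points in balls.}
The group $\Gamma$ is a lattice in $G$, and it is cocompact in case II. Normalise Haar measure by $\vol(G/\Gamma)=1$ and let $B_T=\{g\in G:\|g\|\le T\}$. Let $\Gamma(q)$ be the kernel of reduction modulo $q\cO$. We quote the following from \cite{DRS} and \cite[Theorems 3.1, 3.2 and Proposition 3.4]{NS}.

\begin{lemma}\label{count}
We have $\vol(B_T)\sim cT^\nu$ with $c>0$, and $\vol(B_{(1+\ve)T})=(1+O(\ve))\vol(B_T)$ uniformly for small $\ve>0$. There is an $\eta>0$ such that, uniformly in $q\ge1$ and $\gamma_0\in\Gamma$,
\[
|\Gamma_T\cap\Gamma(q)\gamma_0|=\frac{\vol(B_T)}{[\Gamma:\Gamma(q)]}+O(T^{\nu-\eta}).
\]
\end{lemma}

Fix a compact symmetric neighbourhood $U$ of $1$ in $G$, with $U^2\cap\Gamma=\{1\}$, whose elements have operator norm at most $2$. The sets $\gamma U$ with $\gamma\in\Gamma$ are disjoint, and so are the sets $U\gamma$. Therefore, uniformly in $g\in G$ and $V\ge1$,
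\begin{equation}\label{transl}
|\Gamma\cap gB_V|+|\Gamma\cap B_Vg|\ll\vol(B_{2V})\ll V^\nu .
\end{equation}
Let $\sigma_1(g)\ge\dots\ge\sigma_n(g)$ be the singular values of $g\in G$. Then $\|g^{-1}\|\asymp\sigma_1\cdots\sigma_{n-1}$.

\begin{lemma}\label{degen}
For $M\ge1$, the number of $\gamma\in\Gamma_T$ with $\|\gamma^{-1}\|\ll T^{n-1}/M$ is $O(T^\nu/M)$.
\end{lemma}

\begin{proof}
After thickening by $U$, it suffices to bound the volume of the set where $\sigma_1\ll T$ and $\sigma_1\cdots\sigma_{n-1}\ll T^{n-1}/M$. In Cartan coordinates, Haar measure is bounded by a constant times
\[
\prod_{i<j}\frac{\sigma_i}{\sigma_j}\prod_{i<n}\frac{d\sigma_i}{\sigma_i}=\prod_{i<n}\sigma_i^{2(n-i)}\frac{d\sigma_i}{\sigma_i}.
\]
Insert the factor $T^{n-1}/(M\sigma_1\cdots\sigma_{n-1})\gg1$ and integrate each $\sigma_i$ over $0<\sigma_i\ll T$.
\end{proof}

\subsection{The local densities.}

\begin{lemma}\label{local}
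The function $\rho$ is multiplicative, and $\rho(p)=R/p+O(p^{-3/2})$. In particular $\fS(f)$ converges absolutely, and it vanishes only if $\rho(p)=1$ for some $p$.
\end{lemma}

\begin{proof}
Strong approximation gives multiplicativity. It also shows that the image of $\Gamma$ modulo a large prime $p$ is the full group of elements of reduced norm one.

In both cases $d<n$; in case II this follows from $\cB(F)\le n^2$. Also $\cB(F)>2$, so the leading forms $F_i$ are irreducible over $\C$ and pairwise non-proportional. The ring $\C[x_{ij}]/(\det-1)$ is a unique factorisation domain. Its graded ring for the filtration by degree is the domain $\C[x_{ij}]/(\det)$. A non-trivial factorisation of $f_i$ would thus give one of $F_i$ modulo $\det$, hence one of $F_i$ itself, since $d<n$. So the $f_i$ define distinct geometrically irreducible hypersurfaces in $SL(n)$, and the Lang--Weil estimate applies.
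\end{proof}

\subsection{A model for the von Mangoldt function.}
Let $W$ be the product of the primes $p\le z=\exp(\cL^{1/2})$. We use the Cram\'er--Granville model
\[
\Lambda^\sharp(m)=\frac{W}{\varphi(W)}\mathbf 1_{(m,W)=1},
\]
which is $O(\cL)$. The next lemma is well known.

\begin{lemma}\label{unif}
Let $T\le X\le T^{2d}$, and let $\theta$ be either $\Lambda-\Lambda^\sharp$ or $\mu$. For every $A'>0$, uniformly in $\alpha\in\R$,
\[
\sum_{|m|\le X}\theta(m)e(\alpha m)\ll_{A'}X\cL^{-A'}.
\]
\end{lemma}

\begin{proof}
For $\mu$ this is Davenport's theorem. For $\Lambda-\Lambda^\sharp$ we may sum over $1\le m\le X$. Take $K$ large and choose a reduced fraction with $q\le X\cL^{-K}$ and $|\alpha-a/q|\le\cL^K/(qX)$.

Suppose $q\le\cL^K$. The sums of $\Lambda$ and of $\Lambda^\sharp$ over $m\le t\le X$, $m\equiv b\pmod q$, both equal $\mathbf 1_{(b,q)=1}t/\varphi(q)+O(X\cL^{-3K})$. This follows from the Siegel--Walfisz theorem and the fundamental lemma of the sieve respectively. Partial summation gives the result.

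Suppose $q>\cL^K$. Vinogradov's estimate bounds the sum with $\Lambda$ by $O(X\cL^{4-K/2})$. By the fundamental lemma we may replace $\mathbf 1_{(m,W)=1}$ by $\sum_{k\mid m,\,k\le X^{1/4}}\lambda_k$, where $|\lambda_k|\le1$, at a total cost $O(X\cL^{-K})$. The resulting sum is
\[
\ll\sum_{k\le X^{1/4}}\min\big(X/k,\|k\alpha\|_{\R/\Z}^{-1}\big)\ll(X/q+X^{1/4}+q)\cL\ll X\cL^{1-K}.
\]
All the estimates used here are in \cite[Chapters 5, 6 and 13]{IK}.
\end{proof}

\subsection{The double large sieve.}
We need the inequality of Bombieri \& Iwaniec \cite{BI} with a congruence attached. Let $Z\ge1$, $q\ge1$, $\beta\in\R$ and $\lambda=1+Z^2|\beta|$. A \emph{cell} is the product of a point of $(\Z/q\Z)^m$ with a cube $(Z/\lambda)(k+[0,1)^m)$, $k\in\Z^m$.

\begin{lemma}\label{dls}
Let $(r_i,u_i)$ and $(r_j',v_j)$ be finite families of points of $(\Z/q\Z)^m\times[-Z,Z]^m$. For complex numbers $\xi_i$, $\xi_j'$ we have
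\[
\Big|\sum_{i,j}\xi_i\xi'_j\,e\Big(\frac{r_i\cdot r'_j}{q}+\beta u_i\cdot v_j\Big)\Big|^2\ll_m(q\lambda)^m\sum_{\mathfrak c}\Big(\sum_{(r_i,u_i)\in\mathfrak c}|\xi_i|\Big)^2\sum_{\mathfrak c}\Big(\sum_{(r'_j,v_j)\in\mathfrak c}|\xi'_j|\Big)^2,
\]
where $\mathfrak c$ runs over the cells.
\end{lemma}

\begin{proof}
Write $u_i=(Z/\lambda)(k+s)$ and $v_j=(Z/\lambda)(l+t)$ with $s,t\in[0,1)^m$. The integer vectors $k,l$ have entries at most $2\lambda$ in absolute value. Put $\vartheta=\beta Z^2/\lambda^2$, so that $|\vartheta|=(\lambda-1)/\lambda^2$. Then
\[
\beta u_i\cdot v_j=\vartheta\,k\cdot l+\vartheta(k\cdot t+s\cdot l+s\cdot t).
\]
The last term is a sum of $3m$ products of a bounded function of $i$ and a bounded function of $j$. Expanding its exponential in a Taylor series separates $i$ from $j$, with coefficients whose absolute sum is $O(1)$.

It remains to see that the matrix $e(r\cdot r'/q+\vartheta k\cdot l)$, indexed by cells, has norm $O((q\lambda)^{m/2})$. It is a tensor product of $m$ matrices $e(rr'/q)$, of norm $q^{1/2}$, and $m$ matrices $e(\vartheta kl)$ with $|k|,|l|\le2\lambda$. The latter have norm $O(\lambda^{1/2})$. This is trivial for $\lambda\le2$. For $\lambda>2$ the points $\vartheta k$ split into $O(1)$ sets which are $(2\lambda)^{-1}$-spaced modulo $1$, and the large sieve applies.
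\end{proof}

\subsection{Weyl's inequality for systems.}
This subsection is used only in case II. Let $|\cdot|$ denote the maximum norm. Given $D\ge2$ and $V\ge2$, let $\fM(Q)$ be the set of $\alpha\in[0,1]^R$ such that $|q\alpha-a|\le QV^{-D}$ for some $1\le q\le Q$ and $a\in\Z^R$. Its measure is $O(Q^{R+1}V^{-DR})$. By Dirichlet's theorem it is all of $[0,1]^R$ when $Q\ge V^{DR/(R+1)}$.

The following is Birch's lemma \cite{Bi}, with the refinement of Dietmann \cite{Di} and Schindler \cite{Sc}. We recall the proof because we can only afford to lose logarithms.

\begin{lemma}\label{weyl}
Let $g_1,\dots,g_R\in\Z[z_1,\dots,z_m]$ have degree $D$, and suppose that their parts of degree $D$ form a system of rank $\cB$. If $Q\ge1$ and $\alpha\in[0,1]^R\setminus\fM(Q)$, then
\[
\sum_{|z|\le V}e(\alpha\cdot g(z))\ll_g V^m(\log V)^m\,Q^{-\cB/(2^{D-1}R(D-1))}.
\]
\end{lemma}

\begin{proof}
For $\mathbf h=(h_1,\dots,h_{D-1})\in(\Z^m)^{D-1}$ put $\Psi_i(\mathbf h)=\partial_{h_1}\cdots\partial_{h_{D-1}}\partial_ig\in\Z^R$. Weyl differencing and Davenport's shrinking lemma (\cite[\S2]{Bi}, \cite[Chapters 12 and 13]{Da}) show that the sum $\Sigma$ in question satisfies
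\[
|V^{-m}\Sigma|^{2^{D-1}}\ll(\log V)^mH^{-(D-1)m}N(H)\qquad(1\le H\le V).
\]
Here $N(H)$ counts the $\mathbf h$ with $|\mathbf h|\le H$ and $\|\alpha\cdot\Psi_i(\mathbf h)\|_{\R/\Z}\le H^{D-1}V^{-D}$ for all $i$. Take $H=c\,Q^{1/(R(D-1))}$ with $c>0$ small. We may assume $H\ge1$, and $H\le V$ because $Q<V^{DR/(R+1)}$.

Suppose that the vectors $\Psi_i(\mathbf h)$, with $\mathbf h$ counted by $N(H)$, span $\Q^R$. Cramer's rule, applied to $R$ independent ones, gives $1\le q\ll H^{R(D-1)}$ and $|q\alpha-a|\ll H^{R(D-1)}V^{-D}$. For small $c$ this contradicts $\alpha\notin\fM(Q)$. So there is a $b\ne0$ such that all these $\mathbf h$ lie on the cone $b\cdot\Psi_i(\mathbf h)=0$, $1\le i\le m$. This cone meets the diagonal $h_1=\dots=h_{D-1}$ in dimension at most $m-\cB$, so it has codimension at least $\cB$. Its degree is bounded, and hence $N(H)\ll H^{(D-1)m-\cB}$.
\end{proof}

If $E$ is a linear subspace of codimension $s$, then
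\begin{equation}\label{restrict}
\cB(F)-2s\le\cB(F|_E)\le\cB(F).
\end{equation}
Indeed, the critical points of $c\cdot F$ lying on $E$ are cut out of the critical locus of $c\cdot F$ by $s$ linear equations. They are also cut out of the critical locus of $c\cdot F|_E$ by $s$ homogeneous equations. All these loci are cones, so each equation lowers the dimension by at most one.

\begin{lemma}\label{rank}
Let $F$ be a system of forms on $M_n(\C)$. Then the system $(x,y)\mapsto F(xy)$ has rank at least $\cB(F)^2/(4n^2)$.
\end{lemma}

\begin{proof}
The matrices $y$ of corank $k$ have codimension $k^2$. For such a $y$, the map $x\mapsto xy$ is a linear surjection onto a subspace of codimension $nk$. By \eqref{restrict}, the $x$ with $\nabla_x(c\cdot F(xy))=0$ have codimension at least $\cB(F)-2nk$. So the rank is at least the minimum of $k^2+\max(0,\cB(F)-2nk)$ over real $0\le k\le n$. This minimum is attained at $k=\cB(F)/(2n)$.
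\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}

For a constant $C>0$, put $P=T^{1/2}\cL^C$ and
\[
\Gamma^*=\big\{x\in\Gamma:\ \|x\|\le P,\ \ \|x^{-1}\|\ge T^{(n-1)/2}\cL^{-C}\big\}.
\]
Then $|\Gamma^*|\ll P^\nu$, and for $x\in\Gamma^*$ we have
\begin{equation}\label{regular}
\|x^{-1}\|\ge P^{n-1}\cL^{-nC},\qquad\sigma_{n-1}(x)\gg P\cL^{-nC}.
\end{equation}
Both theorems are consequences of the next two propositions.

\begin{proposition}\label{P1}
For every $A>0$ there is a $C>0$ such that, for all $\Phi:\Gamma\to\C$ with $|\Phi|\le1$,
\[
\sum_{\gamma\in\Gamma_T}\Phi(\gamma)\ll T^\nu\cL^{-A}+\cL^{O(1)}\max_{\cX,\cY\subset\Gamma^*}\Big|\sum_{x\in\cX}\sum_{y\in\cY}\Phi(xy)\Big|.
\]
\end{proposition}

\begin{proposition}\label{P2}
Fix $C>0$. For $\cX,\cY\subset\Gamma^*$ put $\cE(\alpha)=\sum_{x\in\cX}\sum_{y\in\cY}e(\alpha\cdot f(xy))$. Then, uniformly in $\cX$ and $\cY$,
\[
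\int_{[0,1]^R}|\cE(\alpha)|^{3/2}\,d\alpha\ll P^{3\nu-2dR}\cL^{O(1)},
\]
where the implied constants may depend on $C$.
\end{proposition}

\subsection{Deduction of the theorems.}

\subsubsection{\bf The error term}
Let $\Theta:\Z^R\to\C$, which may depend on $T$, satisfy
\begin{equation}\label{Theta}
\sup_{|m|\le X}|\Theta(m)|\ll\cL^R,\qquad\widehat\Theta(\alpha):=\sum_{|m|\le X}\Theta(m)e(-\alpha\cdot m)\ll_{A'}X^R\cL^{-A'}
\end{equation}
for all $A'>0$, all $\alpha$, and all $T^d\le X\le T^{2d}$. We claim that for every $A>0$
\begin{equation}\label{transfer}
\sum_{\gamma\in\Gamma_T}\Theta(f(\gamma))\ll T^\nu\cL^{-A}.
\end{equation}

Take $C$ from Proposition \ref{P1}, with $A+R$ in place of $A$. Choose $X\asymp P^{2d}$ such that $|f(\gamma)|\le X$ whenever $\|\gamma\|\le P^2$. We may set $\Theta(m)=0$ for $|m|>X$. By orthogonality and H\"older's inequality,
\[
\Big|\sum_{x\in\cX}\sum_{y\in\cY}\Theta(f(xy))\Big|=\Big|\int_{[0,1]^R}\widehat\Theta(\alpha)\cE(\alpha)\,d\alpha\Big|\le\|\widehat\Theta\|_3\,\|\cE\|_{3/2}.
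\]
Parseval's identity gives $\|\widehat\Theta\|_3^3\le\|\widehat\Theta\|_\infty\|\widehat\Theta\|_2^2\ll X^{2R}\cL^{2R-A'}$. Proposition \ref{P2} gives $\|\cE\|_{3/2}\ll P^{2\nu}X^{-2R/3}\cL^{O(1)}$. The product is $O(T^\nu\cL^{O(1)-A'/3})$, and the exponent $O(1)$ does not depend on $A'$. Taking $A'$ large and applying Proposition \ref{P1}, we obtain \eqref{transfer}.

By Lemma \ref{unif}, the conditions \eqref{Theta} hold for
\[
\Theta(m)=\prod_{i}\mu(m_i)\qquad\text{and}\qquad\Theta(m)=\prod_i\Lambda(m_i)-\prod_i\Lambda^\sharp(m_i).
\]
This proves the assertions about $\mu$, and it allows us to replace $\Lambda$ by $\Lambda^\sharp$.

\subsubsection{\bf The main term}
It remains to evaluate
\[
\mathcal M=\Big(\frac W{\varphi(W)}\Big)^R\#\{\gamma\in\Gamma_T:(f_1\cdots f_R(\gamma),W)=1\}.
\]
If $\rho(p)=1$ for some $p$, then $\mathcal M=\fS(f)=0$. Otherwise Lemma \ref{local} shows that we have a sieve problem of dimension $R$. By Lemma \ref{count},
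\[
\#\{\gamma\in\Gamma_T:k\mid f_1\cdots f_R(\gamma)\}=\rho(k)|\Gamma_T|+O(k^{n^2}T^{\nu-\eta}).
\]
The fundamental lemma, with level $T^\delta$ and $\delta=\eta/(2n^2+2)$, gives
\[
\mathcal M=|\Gamma_T|\big(1+O(e^{-\delta\sqrt{\cL}})\big)\prod_{p\le z}\frac{1-\rho(p)}{(1-1/p)^R}+O(T^{\nu-\eta/2}\cL^R).
\]
The product is $\fS(f)+O(z^{-1/2})$ by Lemma \ref{local}. This proves Theorems \ref{T1} and \ref{T2}.

\subsubsection{\bf Proof of Corollary \ref{C1}}
Positivity of $\fS(f)$ is part of Lemma \ref{local}. Fix $\ve>0$. Let $\Theta$ be the indicator function of those $m$ for which some $|m_i|$ is a proper prime power or is at most $T^{d-\ve}$. It satisfies \eqref{Theta} trivially, so by \eqref{transfer} the corresponding $\gamma$ are negligible. At every other $\gamma\in\Gamma_T$ we have $(d-\ve)\cL\le\log|f_i(\gamma)|\le d\cL+O(1)$. The asymptotic formula follows on letting $\ve\to0$.

The Zariski closure of a subset of $\Gamma$ is defined over $\Q$. So it suffices to consider an integral polynomial $g$ on $\cO$ which does not vanish identically on $SL(n)$. Take a prime $p\asymp T^\delta$. The zeros of $g$ form a proportion $O(1/p)$ of the image of $\Gamma$ modulo $p$. By Lemma \ref{count}, $g$ has only $O(T^{\nu-\delta})$ zeros in $\Gamma_T$. Hence it cannot vanish at all the points just counted. \qed

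\subsection{Proof of Proposition \ref{P1}.}
Put $M=\cL^A$. A function will be called \emph{tame} if it is Lipschitz, for the Euclidean distance between matrices, with constant $\cL^{O(1)}$.

\subsubsection{\bf Choice of a large minor}
Let $\Delta_1,\dots,\Delta_{n^2}$ be the minors of order $n-1$. Choose tame functions $w_0:M_n(\R)\to[0,1]$ and $\psi:\R\to[0,1]$ as follows. We have $w_0(g)=1$ for $\|g\|\le1-1/M$ and $w_0(g)=0$ for $\|g\|\ge1$. We have $\psi(t)=0$ for $|t|\le1/M$ and $\psi(t)=1$ for $|t|\ge2/M$. The functions
\[
w_k=w_0\,\psi(\Delta_k)\prod_{l<k}\big(1-\psi(\Delta_l)\big)\qquad(1\le k\le n^2)
\]
are tame, and their sum lies in $[0,1]$. For $\gamma\in\Gamma_T$ this sum is $1$ at $\gamma/T$, unless $\|\gamma\|>(1-1/M)T$ or $\|\gamma^{-1}\|\le2nT^{n-1}/M$. By Lemmas \ref{count} and \ref{degen} there are $O(T^\nu/M)$ such exceptions. So it is enough to treat
\[
\Sigma=\sum_{\gamma\in\Gamma}w(\gamma/T)\Phi(\gamma),\qquad w=w_k.
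\]
We assume that $\Delta=\Delta_k$ is the upper left minor. For any other minor, one applies the construction below to $s\gamma s'$ with suitable signed permutation matrices $s,s'\in G$, and then replaces the factors $\ell,u$ by $s^{-1}\ell$, $us'^{-1}$.

\subsubsection{\bf A factorisation in $G$}
Let $w(\gamma/T)\ne0$ and write $\gamma=\left(\begin{smallmatrix}E&b\\ c&*\end{smallmatrix}\right)$ with $E$ of order $n-1$. Then $|\det E|\ge T^{n-1}/M$. Since $\det\gamma=1$, we have $\gamma=\ell(\gamma)u(\gamma)$ with
\[
\ell(\gamma)=\begin{pmatrix}T^{1/2}I&0\\T^{1/2}cE^{-1}&T^{-(n-1)/2}\end{pmatrix},\qquad
u(\gamma)=\begin{pmatrix}T^{-1/2}E&T^{-1/2}b\\0&T^{(n-1)/2}/\det E\end{pmatrix}.
\]
Both factors lie in $G$. Cramer's rule gives $\|cE^{-1}\|\ll M$, so
\begin{equation}\label{lu}
\|\ell(\gamma)\|+\|u(\gamma)\|\ll MT^{1/2}.
\end{equation}

Now suppose $\gamma=xy$ with $x,y\in\Gamma$, and put $X=x/T^{1/2}$, $Y=y/T^{1/2}$. Then
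\begin{equation}\label{H}
u(\gamma)y^{-1}=\ell(\gamma)^{-1}x=H(X,Y):=\begin{pmatrix}\text{first $n-1$ rows of }X\\ \Delta(XY)^{-1}\cdot\text{last row of }\adj(Y)\end{pmatrix}.
\end{equation}
The first $n-1$ rows are read off from $\ell(\gamma)^{-1}x$, and the last row from $u(\gamma)y^{-1}$. The point of \eqref{H} is that $H$ is a fixed rational function of $X$ and $Y$, with denominator $\Delta(XY)$.

\subsubsection{\bf Contribution of the cusp}
Put $M_1=M^{2n^2}$. Call $\gamma$ \emph{bad} if $w(\gamma/T)\neq0$ and the coset $u(\gamma)\Gamma$ does not meet $B_{M_1}$. We claim that there are $O(T^\nu/M)$ bad elements. In case II there are none, since $G/\Gamma$ is compact.

In case I put $\ve=M^{-2n}$. By Minkowski's second theorem, a unimodular lattice with no non-zero vector shorter than $\ve$ has a basis of vectors of length $O(\ve^{1-n})=o(M_1)$. So $u(\gamma)\Z^n$ has a non-zero vector shorter than $\ve$ when $\gamma$ is bad. Let $\Omega$ be the set of $g\in G$ for which $g\Z^n$ has a non-zero vector shorter than $2\ve$. Let $\mathcal F$ be a fundamental domain for $\Omega/\Gamma$. Siegel's mean value theorem gives $\vol(\mathcal F)\ll\ve^n$.

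Let $B=B_{c_1MT^{1/2}}$ with $c_1$ a large constant, and consider
\[
J=\sum_{\gamma\in\Gamma}\vol\{g\in\Omega\cap B:\ \gamma g^{-1}\in B\}.
\]
For bad $\gamma$, the set on the right contains $Uu(\gamma)$, by \eqref{lu}. Thus the number of bad elements is $O(J)$. On the other hand, write $g=\tau y$ with $\tau\in\mathcal F$, $y\in\Gamma$, and put $x=\gamma y^{-1}$. By \eqref{transl},
\[
J=\int_{\mathcal F}|\Gamma\cap B\tau|\,|\Gamma\cap\tau^{-1}B|\,d\tau\ll\ve^n(MT^{1/2})^{2\nu}=M^{-2n}T^\nu.
\]
This proves the claim.

\subsubsection{\bf Separation of the variables}
For $g\in G$ define
\[
\phi(g)=\max\Big(0,\min\Big(1,2-\frac{\|g\|}{M_1}\Big)\Big),\qquad\phi^*(g)=\sum_{y\in\Gamma}\phi(gy),\qquad\chi(g)=\frac{\phi(g)}{\max(1,\phi^*(g))}.
\]
If $\|g\|\le3M_1$, only the $\cL^{O(1)}$ elements with $\|y\|\ll M_1^n$ occur in $\phi^*(g)$. Since $0\le\chi\le1$ and $\chi$ is supported in $B_{2M_1}$, it follows that $\chi$ is tame on $G$. Moreover $\sum_{y\in\Gamma}\chi(gy^{-1})=\min(1,\phi^*(g))$, and this equals $1$ if $g\Gamma$ meets $B_{M_1}$. By the bound for the bad elements and \eqref{H},
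\[
\Sigma=\sum_{x,y\in\Gamma}\mathcal W(X,Y)\Phi(xy)+O(T^\nu/M),\qquad\mathcal W(X,Y)=w(XY)\chi(H(X,Y)).
\]
Here $\mathcal W$ is understood to be $0$ when $w(XY)=0$.

Suppose $\mathcal W(X,Y)\ne0$. Then $x=\ell(xy)H$ and $y=H^{-1}u(xy)$ have norm at most $T^{1/2}M^{O(1)}$. We also have
\[
T^{n-1}/M\le\|(xy)^{-1}\|\le\|x^{-1}\|\,\|y^{-1}\|,
\]
and $\|g^{-1}\|\ll\|g\|^{n-1}$ on $G$. Hence $x,y\in\Gamma^*$ if $C$ is large enough in terms of $n$ and $A$.

On the pairs $(X,Y)$ coming from $\Gamma^*\times\Gamma^*$, the function $\mathcal W$ is tame. To see this, compare two pairs. If $w(XY)$ vanishes at one of them, we use that $w$ is tame and $0\le\chi\le1$. Otherwise the denominator of $H$ is at least $1/M$ in absolute value at both, and we use \eqref{H}.

Finally, divide $\Gamma^*$ into $\cL^{O(1)}$ classes by cubes of side $T^{1/2}\cL^{-K}$. On each product of two classes replace $\mathcal W$ by one of its values. The total error is $O(\cL^{O(1)-K}P^{2\nu})$, with an exponent $O(1)$ independent of $K$. This is $O(T^\nu/M)$ for a large constant $K$. Proposition \ref{P1} follows. \qed

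\subsection{Proof of Proposition \ref{P2} in case I}
We start from the identity
\[
\|xy\|^2=\tr(x^tx\cdot yy^t)=\mathbf u(x)\cdot\mathbf v(y).
\]
Here $m=n(n+1)/2$, the vector $\mathbf u(x)\in\Z^m$ lists the entries of $x^tx$ on and above the diagonal, and $\mathbf v(y)$ lists those of $yy^t$, with the off-diagonal entries doubled. Both vectors lie in $[-Z,Z]^m$ for $Z=2P^2$.

\subsubsection{\bf Gram matrices in a cell}
The next lemma says that a well-conditioned unimodular form is almost determined by its restriction to a coordinate hyperplane. As usual, $\omega$ counts distinct prime factors.

\begin{lemma}\label{complete}
Let $S'$ be a positive definite integral symmetric matrix of order $n-1$, with determinant $D\ge P^{2(n-1)}\cL^{-O(1)}$. The number of positive definite integral matrices
\[
S=\begin{pmatrix}S'&b\\b^t&c\end{pmatrix},\qquad\det S=1,\quad\tr S\le P^2,
\]
is at most $2^{\omega(D)}\cL^{O(1)}$.
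\end{lemma}

\begin{proof}
The condition $\det S=1$ reads $c-b^tS'^{-1}b=1/D$. So $b$ determines $c$. The pairing $b^tS'^{-1}b'\bmod 1$ is well defined on the group $\Z^{n-1}/S'\Z^{n-1}$, which has order $D$. If $b$ is a solution, then $b^tS'^{-1}b\equiv-1/D\pmod1$, so $b$ generates this group. The class of any other solution is therefore $kb$ with $k^2\equiv1\pmod D$. This leaves at most $2^{\omega(D)+1}$ classes.

Two solutions in the same class differ by $S'w$, with $w\in\Z^{n-1}$ and $\|S'w\|\ll P^2$. The eigenvalues of $S'$ are at most $P^2$ and their product is $D$, so each is at least $P^2\cL^{-O(1)}$. Hence $\|w\|\le\cL^{O(1)}$.
\end{proof}

We also need the bound
\begin{equation}\label{divisor}
\sum_{S'}4^{\omega(\det S')}\ll P^\nu\cL^{O(1)},
\end{equation}
where $S'$ runs over the positive definite integral matrices of order $n-1$ and trace at most $P^2$. It follows from a device of van der Corput. Let $D=\det S'\le P^{2(n-1)}$, and let $k$ be the product of the $\lfloor\omega(D)/(n-1)\rfloor$ smallest primes dividing $D$. Then $k\le P^2$ and $\omega(D)\le(n-1)(\omega(k)+1)$. The matrix $S'$ has $\nu/2$ free entries, and its determinant is a non-zero polynomial of degree $n-1$ modulo every prime. So a square-free $k\le P^2$ divides $\det S'$ for $O(P^\nu(n-1)^{\omega(k)}/k)$ matrices. Summing over $k$ gives \eqref{divisor}.

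\begin{lemma}\label{energy}
Let $q\lambda\le2Z$, and let $N(\mathfrak c)$ be the number of $x\in\Gamma^*$ for which $(\mathbf u(x)\bmod q,\mathbf u(x))$ lies in the cell $\mathfrak c$. Then
\[
\sum_{\mathfrak c}N(\mathfrak c)^2\ll P^{2\nu}(q\lambda)^{-\nu/2}\cL^{O(1)}.
\]
The same holds with $\mathbf v$ in place of $\mathbf u$.
\end{lemma}

\begin{proof}
Let $S=x^tx$. The sum of its principal minors of order $n-1$ is $\tr S^{-1}=\|x^{-1}\|^2$. By \eqref{regular}, one of them is at least $P^{2(n-1)}\cL^{-O(1)}$. Split $\Gamma^*$ into $n$ parts according to the position of such a minor. By Cauchy's inequality and symmetry, it suffices to treat the part where it is the determinant of the upper left block $S'$.

The map $x\mapsto S$ is at most $2^nn!$ to one. By Lemma \ref{complete}, each $S'$ therefore comes from at most $2^{\omega(\det S')}\cL^{O(1)}$ elements $x$. If two elements lie in the same cell, their blocks $S'$ and $S''$ satisfy
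\[
2S'\equiv2S''\pmod q,\qquad|S'-S''|\le Z/\lambda.
\]
For given $S'$ this leaves $O((Z/q\lambda)^{\nu/2})$ matrices $S''$. Since $2^{\omega'}2^{\omega''}\le4^{\omega'}+4^{\omega''}$, the sum to be estimated is
\[
\ll\cL^{O(1)}\Big(\frac Z{q\lambda}\Big)^{\nu/2}\sum_{S'}4^{\omega(\det S')}.
\]
Now apply \eqref{divisor}. The proof for $\mathbf v$ is the same, as $\Gamma^*$ is stable under transposition.
\end{proof}

\subsubsection{\bf The average over numerators}
Let $q\le Z$ and $|\beta|\le1/(qZ)$, so that $\lambda=1+Z^2|\beta|$ satisfies $q\lambda\le2Z$. We claim that
\begin{equation}\label{key}
\sum_{\substack{a\bmod q\\(a,q)=1}}\Big|\cE\Big(\frac aq+\beta\Big)\Big|^2\ll_\ve q^{\ve}(q\lambda)^{-n(n-3)/2}P^{4\nu}\cL^{O(1)}.
\end{equation}
The right side is essentially the bound that Lemma \ref{dls} gives for a single $a$. Getting the sum over $a$ for free is what allows us to reach $n=4$.

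The shift $h$ does not affect $|\cE|$. By duality, the left side of \eqref{key} equals
\[
\Big|\sum_{(a,q)=1}\sum_{x\in\cX}\sum_{y\in\cY}c_a\,e\Big(\frac{a\mathbf u(x)\cdot\mathbf v(y)}q+\beta\,\mathbf u(x)\cdot\mathbf v(y)\Big)\Big|^2
\]
for some coefficients with $\sum|c_a|^2=1$. Apply Lemma \ref{dls} to the points $(a\mathbf u(x)\bmod q,\mathbf u(x))$, indexed by the pairs $(a,x)$, and to the points $(\mathbf v(y)\bmod q,\mathbf v(y))$.

Since $\det(a\,x^tx)=a^n$, the residue $a\mathbf u(x)\bmod q$ determines $a^n\bmod q$. So only $O(q^\ve)$ values of $a$ occur in any one cell. For fixed $a$, multiplication by $a$ merely permutes the residues. By Cauchy's inequality, the first sum over cells in Lemma \ref{dls} is
\[
\ll q^\ve\sum_a|c_a|^2\sum_{\mathfrak c}N(\mathfrak c)^2=q^\ve\sum_{\mathfrak c}N(\mathfrak c)^2.
\]
Lemma \ref{energy}, used twice, now gives the bound $q^\ve(q\lambda)^{m-\nu}P^{4\nu}\cL^{O(1)}$. As $m-\nu=-n(n-3)/2$, this is \eqref{key}.

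\subsubsection{\bf The integral over $\alpha$}
For $n\ge4$ we have $n(n-3)/2\ge2$. By H\"older's inequality and \eqref{key},
\[
\sum_{(a,q)=1}\Big|\cE\Big(\frac aq+\beta\Big)\Big|^{3/2}\ll q^{1/4+\ve}(q\lambda)^{-3/2}P^{3\nu}\cL^{O(1)}.
\]
By Dirichlet's theorem, the arcs with $q\le Z$ and $|\beta|\le1/(qZ)$ cover $\R/\Z$. Therefore
\[
\int_0^1|\cE(\alpha)|^{3/2}d\alpha\ll P^{3\nu}\cL^{O(1)}\sum_{q\ge1}q^{-5/4+\ve}\int_\R\frac{d\beta}{(1+Z^2|\beta|)^{3/2}}\ll P^{3\nu-4}\cL^{O(1)}.
\]
This is Proposition \ref{P2} in case I. \qed

\subsection{Proof of Proposition \ref{P2} in case II}
Identify $\cO$ with $\Z^{n^2}$ by a basis, so that $|x|\asymp\|x\|$. For $L>0$ put $\cH_L=\{k\in\cO:|k|\le L\}$.

\subsubsection{\bf Units in a progression}

\begin{lemma}\label{prog}
Uniformly for $x_0\in\cO$, $q\ge1$ and $1\le L\le P$, we have
\[
|\Gamma^*\cap(x_0+q\cH_L)|\ll L^\nu(P/L)^n\cL^{O(1)}.
\]
\end{lemma}

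\begin{proof}
Write $L=P^s$ with $0\le s\le1$. Let $x\in\Gamma^*$ have Cartan decomposition $x=k_1ak_2$. Since $G/\Gamma$ is compact, $a^{1-s}k_2=\tau x_2$ with $x_2\in\Gamma$ and $\tau$ in a fixed compact set. Then $x=x_1x_2$ with $x_1=k_1a^s\tau\in\Gamma$. By \eqref{regular},
\[
\|x_1\|\ll L,\qquad\sigma_{n-1}(x_1)\ge L\cL^{-O(1)},\qquad\|x_2\|\ll P/L.
\]
There are $O(L^\nu)$ choices for $x_1$. Fix one, and suppose that $x_1x_2$ and $x_1x_2'$ both lie in $x_0+q\cH_L$. As $x_1$ is a unit of $\cO$, the element $w=(x_2-x_2')/q$ lies in $\cO$. It satisfies $\|x_1w\|\ll L$ and $\|w\|\ll P/L$.

After left multiplication by a rotation depending only on $x_1$, the first $n-1$ rows of $w$ have length at most $\cL^{O(1)}$, and the last row has length $O(P/L)$. A box with these sides contains $O((P/L)^n\cL^{O(1)})$ points of the fixed lattice $\cO$.
\end{proof}

\subsubsection{\bf Smoothing the two factors}
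Let $D=2d$, and choose $V\asymp P$ such that $|x|+2P\le V$ on $\Gamma^*$. Define $\fM(Q)$ with these values of $D$ and $V$. We claim that for $Q\ge1$
\begin{equation}\label{shell}
\cE(\alpha)\ll P^{2\nu}Q^{-R-1}\cL^{O(1)}\qquad\text{for }\alpha\in\fM(2Q)\setminus\fM(Q).
\end{equation}

Write $\alpha=a/q+\beta$ with $q\le2Q$ and $q|\beta|\ll QP^{-D}$, and put $L=PQ^{-R-2}$. For $x,y\in\Gamma^*$ and $k,k'\in\cH_L$, the difference $f((x+qk)(y+qk'))-f(xy)$ is divisible by $q$ and is $O(qLP^{D-1})$. Hence these shifts change $e(\alpha\cdot f(xy))$ by $O(QL/P)=O(Q^{-R-1})$. Averaging over them gives
\begin{equation}\label{smooth}
\cE(\alpha)=\sum_{\substack{x,y\in\cO\\|x|,|y|\le V}}\xi_\cX(x)\xi_\cY(y)e(\alpha\cdot f(xy))+O(P^{2\nu}Q^{-R-1}),
\end{equation}
where $\xi_\cX(x)=|\cX\cap(x+q\cH_L)|/|\cH_L|$, and similarly for $\cY$. We have $\|\xi_\cX\|_1=|\cX|\ll P^\nu$. Also
\[
\|\xi_\cX\|_\infty\ll P^{-n}(P/L)^{2n}\cL^{O(1)}.
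\]
This follows from Lemma \ref{prog} if $L\ge1$, and it is trivial if $L<1$. Consequently
\begin{equation}\label{l2}
\|\xi_\cX\|_2\|\xi_\cY\|_2\ll P^{\nu-n}Q^{2n(R+2)}\cL^{O(1)}.
\end{equation}

\subsubsection{\bf The sum over the full box}
Let $\mathcal K$ be the matrix $e(\alpha\cdot f(xy))$ indexed by $|x|,|y|\le V$. Its operator norm satisfies
\[
\|\mathcal K\|_{\rm op}^4\le\tr\big((\mathcal K\mathcal K^*)^2\big)=\sum_{|x|,|x'|,|y|,|y'|\le V}e\big(\alpha\cdot(f(xy)-f(x'y)-f(xy')+f(x'y'))\big).
\]
On the subspace $x'=y'=0$, the leading forms of the system on the right reduce to $F(xy)$. By \eqref{restrict}, Lemma \ref{rank} and the hypothesis of Theorem \ref{T2}, their rank is at least
\[
\cB(F)^2/(4n^2)\ge4^{d+3}dR^2n.
\]
Since $4\cdot2^{D-1}R(D-1)\le4^{d+1}dR$, Lemma \ref{weyl} gives
\[
\|\mathcal K\|_{\rm op}\ll P^{n^2}Q^{-16Rn}\cL^{O(1)}.
\]
Combine this with \eqref{smooth} and \eqref{l2}. We have $\nu-n+n^2=2\nu$ and $16Rn\ge2n(R+2)+R+1$, so \eqref{shell} follows.

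The cube $[0,1]^R$ is covered by $\fM(1)$ and $O(\cL)$ sets $\fM(2Q)\setminus\fM(Q)$, each of measure $O(Q^{R+1}P^{-2dR})$. Using \eqref{shell} on the latter and the trivial bound $\cE\ll P^{2\nu}$ on $\fM(1)$, we get
\[
\int_{[0,1]^R}|\cE(\alpha)|^{3/2}d\alpha\ll P^\nu\int_{[0,1]^R}|\cE(\alpha)|\,d\alpha\ll P^{3\nu-2dR}\cL^{O(1)}.
\]
This completes the proof of Proposition \ref{P2}. \qed

\end{document}
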